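\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spann}{span}

\begin{document}
\title[Constant principal curvatures and homogeneity]{Constant principal curvatures and homogeneity in complex projective and hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real hypersurface with constant principal curvatures in a complex hyperbolic space is an open part of a homogeneous hypersurface as soon as one of its principal curvatures is multiple. The same holds in complex projective spaces if a non-zero principal curvature is multiple. The results are local and require no assumption on the Hopf vector field.
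\end{abstract}

\maketitle

\section{Introduction}

A basic task of submanifold geometry is to recognize the orbits of isometric actions from local data. For hypersurfaces there is an obvious necessary condition: the principal curvatures of an orbit are constant. To what extent this condition is sufficient has been studied since the work of Segre and Cartan, who showed that it characterizes homogeneous hypersurfaces in Euclidean and real hyperbolic spaces.

In other symmetric spaces of rank one the condition is far from sufficient. There are inhomogeneous hypersurfaces with constant principal curvatures in spheres \cite{FKM} and in the Cayley hyperbolic plane \cite{DD13}. D\'\i az-Ramos, Dom\'\i nguez-V\'azquez and Rodr\'\i guez-V\'azquez \cite{DDR} found uncountably many families of them in quaternionic hyperbolic spaces, while completing the list of homogeneous hypersurfaces in rank one. In the complex projective and hyperbolic spaces $\C P^n$ and $\C H^n$ no such example is known. The classification of real hypersurfaces with constant principal curvatures in these two spaces has been open since Takagi's work in the seventies; see \cite{NR} and the introduction of \cite{DD11}.

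The homogeneous examples are well understood. In $\C P^n$ they are the tubes around a totally geodesic $\C P^k$, the complex quadric, or the standard embeddings of $\C P^1\times\C P^k$, $G_2(\C^5)$ and $\mathsf{SO}(10)/\mathsf{U}(5)$ \cite{Ta73}. In $\C H^n$ they are the horospheres, the tubes around a totally geodesic $\C H^k$ or $\R H^n$, the Lohnherr hypersurface and its equidistant hypersurfaces, and the tubes around the Berndt--Br\"uck submanifolds $W^{2n-k}_\varphi$ \cite{BT}.

Progress on the converse has been measured by two integers. Let $M$ be a real hypersurface with constant principal curvatures and unit normal $\xi$, and let $J$ be the complex structure. We denote by $g$ the number of distinct principal curvatures, and by $h$ the maximum over $M$ of the number of principal curvature spaces that are not orthogonal to $J\xi$. Thus
\[
1\le h\le g\le 2n-1.
\]
Homogeneity is known for $g\le 3$, by results of Takagi \cite{Ta75}, Wang \cite{Wa83}, Montiel \cite{Mo}, and Berndt and D\'\i az-Ramos \cite{BD06,BD07}. It was proved for $h=1$ by Kimura \cite{Ki} and Berndt \cite{Be}, and for $h=2$ by D\'\i az-Ramos and Dom\'\i nguez-V\'azquez \cite{DD11}. It is also known if $M$ is assumed to be isoparametric, that is, if its nearby parallel hypersurfaces have constant mean curvature \cite{Wa82,GTY,DDS}. To our knowledge, no case with $g\geq 4$ and $h\geq 3$ had been settled.

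Our first result treats all values of $g$ and $h$ in the hyperbolic case, except for $g=h=2n-1$.

\begin{theoremA}
Let $M$ be a connected real hypersurface with constant principal curvatures in $\C H^n$, $n\ge3$. The following conditions are equivalent:
\begin{enumerate}[\rm (i)]
\item $M$ is an open part of a homogeneous hypersurface;
\item some principal curvature of $M$ is multiple;
\item $h<2n-1$.
\end{enumerate}
\end{theoremA}

In the projective case the principal curvature $0$ plays a special role.

\begin{theoremB}
Let $M$ be a connected real hypersurface with constant principal curvatures in $\C P^n$, $n\ge3$. Then $M$ is an open part of a homogeneous hypersurface if and only if some non-zero principal curvature of $M$ is multiple. If this is not the case, then $h=g$, and either $g=2n-1$, or $M$ is minimal, $g\equiv 7\pmod 8$ and $g>2n-1-2\log_2 n$.
\end{theoremB}

Recall that $n=2$ is covered by the results for $g\le3$. We stress that Theorems~A and~B do not close the problem completely. We do not decide whether, for $n\geq3$, there are hypersurfaces with $g=h=2n-1$, or hypersurfaces of the last type in Theorem~B. Every other case is classified. For instance, we obtain:

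\begin{theoremC}
A connected real hypersurface with constant principal curvatures in $\C P^n$ or $\C H^n$, $n\geq 2$, is an open part of a homogeneous hypersurface in each of the following cases:
\begin{enumerate}[\rm (i)]
\item $g\neq h$, or one of the numbers $g$, $h$ is even;
\item $h\le4$, or $h\le 6$ and $n\ge4$;
\item $h\le 2n-1-2\log_2n$.
\end{enumerate}
\end{theoremC}

In particular, $h=3$ does not occur in $\C P^n$, and in $\C H^n$ it characterizes the tubes around $W^{2n-k}_\varphi$ with $\varphi\in(0,\pi/2)$.

The proof has three ingredients. The first is a reflection formula. A principal vector orthogonal to $J\xi$ is tangent to a conic along which the shape operator is a rational function. By comparing opposite points of the complexified conic we find that the lengths of all the projections of $J\xi$ are governed by a single function (Proposition~\ref{prop:reflection}). Comparing opposite normal vectors of a focal manifold is a classical device for isoparametric hypersurfaces in spheres \cite{Mu}, and lifting by the Hopf map is also standard \cite{Wa82,DDS}. The point here is that the comparison is effective although the lift is not known to be isoparametric. The second ingredient is an algebraic equation satisfied by the limit of the shape operator at the end of an unbounded conic (Proposition~\ref{prop:limit}). The third is a count of critical points of a Laurent polynomial, which excludes a resonant case that only arises in $\C H^n$. These arguments reduce our theorems to the earlier classifications quoted above.

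Section~\ref{sec:prelim} fixes notation and states those classifications. The reflection formula is derived in Section~\ref{sec:reflection}, and unbounded conics are studied in Section~\ref{sec:unbounded}. The two are combined in Section~\ref{sec:horizontal}, and Theorems~A, B and~C are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We collect here the structure equations of a real hypersurface and of its lift by the Hopf map. Details can be found in \cite{NR} and \cite[\S2]{DDS}.

\subsection{Real hypersurfaces}\hfill

Let $\bar M$ be $\C P^n$ or $\C H^n$, $n\geq2$, with holomorphic sectional curvature $4\e$, where $\e=1$ or $\e=-1$, respectively. From now on, $M$ is a connected real hypersurface of $\bar M$ with constant principal curvatures. Having constant mean curvature, $M$ is real analytic. Hence $h$ does not change if we pass to an open subset, and if a non-empty open subset of $M$ lies in a homogeneous hypersurface, then so does $M$. We may therefore assume that $M$ is embedded and has a unit normal field $\xi$. For brevity, we call $M$ \emph{standard} if it is an open part of a homogeneous hypersurface.

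Let $S$ be the shape operator, $U=-J\xi$ the Hopf vector field, and $\phi v$ the tangential part of $Jv$. Then
\begin{gather}
\nabla_vU=\phi Sv,\qquad (\nabla_v\phi)w=\la w,U\ra Sv-\la Sv,w\ra U,\label{eq:structure}\\
(\nabla_vS)w-(\nabla_wS)v=\e\bigl(\la v,U\ra\phi w-\la w,U\ra\phi v-2\la\phi v,w\ra U\bigr).\label{eq:codazzi}
\end{gather}
For a principal curvature $\mu$, let $T_\mu$ be its eigenspace, $m_\mu$ its multiplicity, and $b_\mu\colon M\to[0,1]$ the \emph{squared} length of the projection of $U$ onto $T_\mu$. We encode the numbers $b_\mu(p)$ in the rational function
\[
\Phi_p(x)=x+\e\la (S_p-x)^{-1}U,U\ra=x+\e\sum_\mu\frac{b_\mu(p)}{\mu-x}.
\]
We say that a principal curvature $\lambda$ is \emph{horizontal} if $T_\lambda\cap U^\perp\neq0$ at every point, that is, if $m_\lambda\ge2$ or $b_\lambda\equiv0$. There is a horizontal principal curvature if and only if $h<2n-1$.

\subsection{Known classification results}\hfill

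We will use the following results.

\begin{theorem}\label{th:known}
A connected real hypersurface $M$ of $\bar M$ with constant principal curvatures is standard if one of the following conditions holds:
\begin{enumerate}[\rm (i)]
\item $g\le3$ \textup{\cite{Ta75,Wa83,Mo,BD06,BD07}};
\item $h\le2$ \textup{\cite{Ki,Be,DD11}};
\item $M$ is isoparametric \textup{(}see \textup{\cite[\S1]{DDS}} for $\C H^n$, and \textup{\cite{Wa82,Ki}}, \textup{\cite[\S1]{GTY}} for $\C P^n$\textup{)}.
\end{enumerate}
\end{theorem}

\subsection{The Hopf map}\hfill

We regard $\C^{n+1}$ as a real vector space with complex structure $J$ and scalar product $\la z,w\ra=\operatorname{Re}(\e z_0\bar w_0+\sum_{j\ge1}z_j\bar w_j)$. Let $\pi\colon\{z:\la z,z\ra=\e\}\to\bar M$ be the Hopf map, and put $\tilde M=\pi^{-1}(M)$. We identify tangent vectors of $\bar M$ with their horizontal lifts. Thus $T_{\pi(z)}M$ becomes $H_z=\{z,Jz,\xi\}^\perp$, and $T_z\tilde M=H_z\oplus\R Jz$. The shape operator $\tilde S=-d\xi$ of $\tilde M$ is given by
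\begin{equation}\label{eq:lift}
\tilde SJz=U,\qquad \tilde Sv=Sv+\e\la v,U\ra Jz\quad (v\in H_z).
\end{equation}
Taking the Schur complement of the block $S-x$ we get
\begin{equation}\label{eq:schur}
\det(\tilde S_z-x)=-\det(S-x)\,\Phi_z(x),\qquad
\la(\tilde S_z-x)^{-1}Jz,Jz\ra=-\frac{\e}{\Phi_z(x)}.
\end{equation}

\begin{lemma}\label{lemma:constant}
If $\Phi_p$ is independent of $p$ on a non-empty open subset of $M$, then $M$ is standard.
\end{lemma}

\begin{proof}
By \eqref{eq:schur}, the characteristic polynomial of $\tilde S$ is constant over that subset. The shape operators of the hypersurfaces parallel to $\tilde M$ are conjugate to $(\tilde S+\e\theta)(1-\theta\tilde S)^{-1}$ with $\theta$ constant, so their traces are constant. The Hopf map preserves parallelism and, by \eqref{eq:lift}, mean curvature. Hence the subset is isoparametric, and Theorem~\ref{th:known}(iii) applies.
\end{proof}

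\section{Reflection method}\label{sec:reflection}

In this section we fix a horizontal principal curvature $\lambda$ and put
\[
\kappa=\lambda^2+\e.
\]
We first extend the shape operator beyond $M$ along certain conics, and then compare its values at opposite points.

\subsection{Continuation along conics}\label{subsec:conics}\hfill

By \eqref{eq:lift}, $T_\lambda\cap U^\perp\subset\ker(\tilde S-\lambda)$. Let $\Omega$ be the open subset of $\tilde M$ where $\tilde S-\lambda$ has its maximal rank $d<2n$, and fix $o\in\Omega$. The map $z\mapsto\xi_z+\lambda z$ has differential $\lambda-\tilde S$. Near $o$ it is therefore a submersion onto a $d$-dimensional submanifold $F$ of $\C^{n+1}$. Let $f=\xi_o+\lambda o$, let $L$ be the local fiber over $f$, and put $V=T_fF$. Then $V=\Image(\tilde S_z-\lambda)$ for all $z\in L$, and in particular
\begin{equation}\label{eq:Jf}
Jf=-(\tilde S_z-\lambda)Jz\in V.
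\end{equation}
The scalar product may be degenerate on $V$; this will cause no difficulty. We have $f\in V^\perp$, $\la f,f\ra=\e\kappa$, and
\[
L\subset\Q=\{z\in V^\perp:\la z,z\ra=\e,\ \la z,f\ra=\e\lambda\}.
\]
For $z\in\Q$, the vectors $z$ and $\xi_z:=f-\lambda z$ of $V^\perp$ are orthonormal. Hence $\Q$ is a manifold of dimension $2n-d$, and $L$ is open in $\Q$.

For $\zeta\in V^\perp$, let $\sigma_\zeta(v,w)=\la D_vw,\zeta\ra$, where $D$ is the flat connection of $\C^{n+1}$ and $w$ is extended to a vector field tangent to $F$. This is a symmetric bilinear form on $V$ that depends linearly on $\zeta$. Its determinant $a(\zeta)$ in a fixed basis of $V$ is a homogeneous polynomial of degree $d$.

\begin{lemma}\label{lemma:sigma}
For $z\in L$, $v\in T_z\tilde M$ and $w,w'\in V$ we have
\begin{equation}\label{eq:sigma}
\sigma_z\bigl((\tilde S_z-\lambda)v,w\bigr)=\la v,w\ra,\qquad \sigma_f(w,w')=-\la w,w'\ra.
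\end{equation}
In particular, $a(z)\ne0$.
\end{lemma}

\begin{proof}
A vector field tangent to $F$, pulled back to $\tilde M$, is orthogonal to $z$ and to $\xi_z+\lambda z$. Differentiating these two relations gives \eqref{eq:sigma}. Since $T_z\tilde M$ is non-degenerate and contains $V$, every linear form on $V$ is of the form $\la v,\cdot\ra$. Thus $\sigma_z$ is non-degenerate.
\end{proof}

We now complexify the real vector space $\C^{n+1}$, extending $J$ linearly and all bilinear forms bilinearly. Let $z$ be any real or complex point of $\Q$ with $a(z)\neq0$. The first formula in \eqref{eq:sigma}, with the requirement $(\tilde S_z-\lambda)v\in V$, \emph{defines} a self-adjoint operator $\tilde S_z$ on $\{z,f\}^\perp$. Since $Jf\in V$, we have $\la Jz,f\ra=0$. We define $S_z$ as the compression of $\tilde S_z$ to $H_z=\{z,Jz,f\}^\perp$, and we put $U_z=-J\xi_z$. These objects are rational in $z$, regular where $a(z)\ne0$, and agree with the geometric ones on $L$.

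Choose a unit vector $X_o\in T_\lambda\cap U^\perp$ at $o$. Then $E=\spann\{o,\xi_o,X_o\}$ is contained in $V^\perp$ and orthogonal to $JE$. The unit speed parametrization of the conic $\Q\cap E$ with $z(0)=o$ and $z'(0)=X_o$ satisfies
\begin{equation}\label{eq:conic}
z''=-\e z+\lambda\xi_z=\lambda f-\kappa z.
\end{equation}
If $\kappa=0$, then $z$ is a polynomial in $\tau:=t$. If $\kappa\ne0$, there are constant vectors $\nu_\pm$ such that
\begin{equation}\label{eq:param}
z=f_0+\tau\nu_++\tau^{-1}\nu_-,\qquad\text{where } f_0=\frac\lambda\kappa f,\quad \tau=e^{t\sqrt{-\kappa}}.
\end{equation}
In both cases $z(t)\in L$ for small $t$, and this yields the following \emph{continuation principle}: any identity between rational functions of $\tau$ that follows from the geometry of $M$ holds for all complex $\tau$ at which both sides are defined.

Thus, along the complex conic, $S_z$ has constant characteristic and minimal polynomials. Its spectral projections are fixed polynomials in $S_z$, so each $b_\mu$ extends to a rational function of $\tau$. Equations \eqref{eq:lift}, \eqref{eq:schur} and \eqref{eq:Jf} remain valid. For real $t$ the space $H_z$ is positive definite, and therefore $S_z$ is bounded and $0\le b_\mu\le1$.

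\subsection{The reflection formula}\hfill

Assume that $\lambda\ne0$ and $\kappa\ne0$. The point of the conic opposite to $z$ is $z^*=2f_0-z$; by \eqref{eq:param}, it is obtained by replacing $\tau$ with $-\tau$. Besides the spectral variable $x$ we will use
\[
\delta=x-\lambda\qquad\text{and}\qquad y=y(x)=1+\frac{\kappa}{\lambda\delta}.
\]
Note that $x=\infty$ and $x=\lambda$ correspond to $y=1$ and $y=\infty$, respectively. We define
\[
q(y)=\prod_{\mu\ne\lambda}\bigl(y-y(\mu)\bigr)^{m_\mu},\qquad
\Delta(y)=(\lambda^2+3\e)y^2+3\lambda^2+\e,
\]
and
\begin{equation}\label{eq:Phi01}
\Phi^0(x)=\frac{\kappa^2}{2\lambda}\,\frac{(y+1)^3}{(y-1)\Delta(y)},\qquad
\Phi^1(x)=(-1)^{d+1}\frac{\kappa^2}{2\lambda}\,\frac{(y-1)^2}{\Delta(y)}\,\frac{q(-y)}{q(y)}.
\end{equation}
These two functions do not depend on the point $o\in\Omega$.

\begin{proposition}\label{prop:reflection}
At every point $z$ of the complex conic with $a(z)\ne0$ we have
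\[
\Phi_z=\Phi^0+\rho(z)\,\Phi^1,\qquad\text{where }\rho(z)=\frac{a(z^*)}{a(z)}.
\]
Moreover, there is a constant $c_0\neq0$ such that
\begin{equation}\label{eq:det}
a\bigl(z+(y-1)f_0\bigr)=c_0\,a(z)\,q(y)\,\frac{\Phi_z(x)}{\delta}.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to consider generic $z$ and $x$. Put $\zeta=z+f/\delta=z+(y-1)f_0$. Replacing $(z,y)$ with $(z^*,-y)$ changes $\zeta$ into $-\zeta$. We will compute two functions of $\zeta$ and use their parity.

By \eqref{eq:sigma}, for $w,w'\in V$ we have
\begin{equation}\label{eq:pencil}
\sigma_z\bigl((\tilde S_z-x)w,w'\bigr)=-\delta\,\sigma_\zeta(w,w').
\end{equation}
The operator $\tilde S_z-x$ preserves $V$ and acts as $-\delta$ on the quotient by $V$. Hence $\det(\tilde S_z-x)=\delta^{2n}a(\zeta)/a(z)$. As $\det(S-x)$ is a non-zero constant multiple of $\delta^{2n-1}q(y)$, Equation \eqref{eq:det} follows from \eqref{eq:schur}. Write $\Psi=\Phi_z(x)/\delta$, and let $\Psi^*$ be the value of this expression at $(z^*,-y)$. Since $a(-\zeta)=(-1)^da(\zeta)$, we obtain
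\begin{equation}\label{eq:first}
\frac{\Psi}{\Psi^*}=(-1)^d\rho(z)\,\frac{q(-y)}{q(y)}.
\end{equation}

Next, define $w_\zeta\in V$ by $\sigma_\zeta(w_\zeta,\cdot)=\la Jf,\cdot\ra$, and put $\Gamma(\zeta)=\la w_\zeta,Jf\ra$. This is an odd function of $\zeta$. Let $A=\tilde S_z-\lambda$. From \eqref{eq:sigma} and \eqref{eq:pencil} we get $(A-\delta)w_\zeta=-\delta AJf$. Using \eqref{eq:Jf} and \eqref{eq:schur},
\begin{align*}
\Gamma(\zeta)&=-\delta\,\la A^3(A-\delta)^{-1}Jz,Jz\ra
=-\delta\,\bigl\la\bigl(A^2+\delta A+\delta^2+\delta^3(A-\delta)^{-1}\bigr)Jz,Jz\bigr\ra\\
&=-\e\Bigl(\kappa\delta-\lambda\delta^2+\delta^3-\frac{\delta^3}{\Psi}\Bigr).
\end{align*}
We substitute $\delta=\kappa/(\lambda(y-1))$ and multiply the identity $\Gamma(\zeta)+\Gamma(-\zeta)=0$ by $\e\lambda^3(y^2-1)^3/\kappa^3$. The result is
\[
\frac{(y+1)^3}{\Psi}-\frac{(y-1)^3}{\Psi^*}=6y^2+2-\frac{4\lambda^2}{\kappa}(y^2-1)=\frac{2\Delta(y)}{\kappa}.
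\]
Multiplying by $\Psi$ and inserting \eqref{eq:first} gives the formula for $\Phi_z$.
\end{proof}

\section{Unbounded lines of curvature}\label{sec:unbounded}

Throughout this section $\e=-1$ and $\lambda$ is a horizontal principal curvature with $|\lambda|\le1$, that is, $\kappa\le0$. The conic of \S\ref{subsec:conics} is then unbounded. We derive a differential equation for the shape operator along it and let $t$ tend to infinity.

Put $X=z'$, $Y=JX$ and $W=(E+JE)^\perp$. The orthogonal complement of $X$ in $H_z$ is
\[
\mathcal E=\R U\oplus\R Y\oplus W.
\]
By means of the frame $U,Y$ and the fixed subspace $W$, we view $\mathcal E$ as a Euclidean space independent of $t$. For $v\in\mathcal E$ we write $v_1=\la v,U\ra$ and $v_2=\la v,Y\ra$. Let $B=S-\lambda$. Since $X\in V^\perp$, we have $BX=0$, so $B$ preserves $\mathcal E$. Let $G$ be the operator that vanishes on $\ker B$ and inverts $B$ on $\Image B$. It is a polynomial in $B$ with constant coefficients.

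\begin{lemma}\label{lemma:ode}
Let $t$ be small, $v\in\mathcal E$, $w=Bv$, and $P=(\nabla_XS)v-v_1Y-2v_2U$. Then $BGP=P$ and
\[
\la(\nabla^2_{X,X}S)v,v\ra=2\la GP,P\ra+\kappa\la v,w\ra+\lambda\|w\|^2-6v_2w_2-3\lambda v_1^2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:codazzi}, $P=(\nabla_vS)X$. Extend $X$ to a section of $T_\lambda$ along the geodesic of $M$ with initial velocity $v$, and denote covariant derivatives along it by dots. Differentiating $BX=0$ gives $P=\dot BX=-B\dot X$, whence $BGP=P$. Differentiating again,
\begin{equation}\label{eq:vv}
\la(\nabla^2_{v,v}S)X,X\ra=-2\la\dot X,\dot BX\ra=2\la GP,P\ra.
\end{equation}
Equation \eqref{eq:codazzi} also implies the tensor identity
\[
\la(\nabla_{Z}S)Z',Z'\ra=\la(\nabla_{Z'}S)Z,Z'\ra+3\la Z',U\ra\la\phi Z,Z'\ra.
\]
We differentiate it in the direction $X$ and evaluate at $(Z,Z')=(X,v)$; then we differentiate it in the direction $v$ and evaluate at $(Z,Z')=(v,X)$. By \eqref{eq:structure}, the outcome is
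\begin{align*}
\la(\nabla^2_{X,X}S)v,v\ra&=\la(\nabla^2_{X,v}S)X,v\ra+3\lambda(v_2^2-v_1^2),\\
\la(\nabla^2_{v,v}S)X,X\ra&=\la(\nabla^2_{v,X}S)X,v\ra+3v_2(w_2+\lambda v_2).
\end{align*}
Finally, the Gauss equation gives $R(v,X)X=-v-3v_2Y+\lambda Sv$, so by the Ricci identity
\[
\la(\nabla^2_{X,v}S-\nabla^2_{v,X}S)X,v\ra=\la R(v,X)X,w\ra=\kappa\la v,w\ra+\lambda\|w\|^2-3v_2w_2.
\]
The last three formulas and \eqref{eq:vv} prove the lemma.
\end{proof}

\begin{proposition}\label{prop:limit}
As $t\to+\infty$, the operators $B$ and $G$ on $\mathcal E$ converge. Denote the limits again by $B$ and $G$. For $v\in\mathcal E$, put $w=Bv$ and
\[
P_0=(\lambda w_1-v_1)Y-(\lambda w_2+2v_2)U.
\]
Then $P_0\in\Image B$ and
\begin{equation}\label{eq:limit}
2\la GP_0,P_0\ra+\kappa\la v,w\ra+\lambda\|w\|^2-2\lambda^2(v_1w_1+v_2w_2)-6v_2w_2+\lambda v_1^2-8\lambda v_2^2=0.
\end{equation}
\end{proposition}

\begin{proof}
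The curve $z(t)$ is horizontal, so covariant derivatives along it are the $H_z$-components of ordinary derivatives. By \eqref{eq:conic}, $\nabla_XX=0$, $\nabla_XU=\lambda Y$, $\nabla_XY=-\lambda U$, and the vectors of $W$ are parallel. Hence $\nabla_X$ acts on endomorphisms of $\mathcal E$ as $d/dt+\lambda[K,\cdot\,]$, where $Kv=v_1Y-v_2U$. In this way the statements of Lemma~\ref{lemma:ode} become identities between rational functions of $\tau$, and they hold for all large $t$.

The entries of $B$ are rational in $\tau$ and bounded as $\tau\to+\infty$. Therefore they converge, and their first and second derivatives with respect to $t$ tend to zero. The limit has the same eigenvalues and multiplicities, and $G$ converges as well. In the limit, Lemma~\ref{lemma:ode} holds with $\nabla_XS$ replaced by $\lambda[K,B]$ and $\nabla^2_{X,X}S$ by $\lambda^2[K,[K,B]]$. Then $P=P_0-\lambda BKv$, so $P_0\in\Image B$, and
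\begin{align*}
\la GP,P\ra&=\la GP_0,P_0\ra-2\lambda\la P_0,Kv\ra+\lambda^2\la BKv,Kv\ra,\\
\la P_0,Kv\ra&=\lambda(v_1w_1+v_2w_2)-v_1^2+2v_2^2,\\
\la[K,[K,B]]v,v\ra&=2\la BKv,Kv\ra-2(v_1w_1+v_2w_2).
\end{align*}
Substituting these expressions yields \eqref{eq:limit}.
\end{proof}

This settles the values of $\lambda$ for which the reflection formula is not available in $\C H^n$.

\begin{proposition}\label{prop:special}
If $M\subset\C H^n$ has a horizontal principal curvature $\lambda\in\{0,1,-1\}$, then $M$ is standard.
\end{proposition}

\begin{proof}
We show that the limit operator $B$ has rank at most $2$. Then $g\le3$, and Theorem~\ref{th:known}(i) applies.

Let $\lambda=0$. Then $P_0=-v_1Y-2v_2U$, and \eqref{eq:limit} reads $\la v,w\ra+6v_2w_2=2\la GP_0,P_0\ra$. Polarizing, for $v'\in W$ and $v\in\mathcal E$ we get $\la Bv',v\ra+3v_2\la Bv',Y\ra=0$. The choice $v=Y$ gives $\la Bv',Y\ra=0$, and consequently $Bv'=0$. Thus $\rank B\le2$.

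In the remaining case we may assume $\lambda=1$, after reversing $\xi$ if necessary. Consider the linear forms $s_1=w_1-v_1$ and $s_2=w_2+2v_2$ of $v$. Then $P_0=s_1Y-s_2U$, and \eqref{eq:limit} can be written as
\begin{equation}\label{eq:horo}
\|Bv-v_1U\|^2+2w_2^2=2s_2^2-2\la GP_0,P_0\ra.
\end{equation}
Hence $Bv=v_1U$ on $\ker s_1\cap\ker s_2$. Suppose that $\rank B\ge3$. Then $B$ does not vanish on this subspace, which therefore contains a vector $e$ with $e_1=1$ and $Be=U$. From $s_2(e)=0$ we get $e_2=0$. Since $U$ and $P_0$ lie in $\Image B$, it follows that $\la GU,U\ra=1$ and $\la GP_0,U\ra=\la P_0,e\ra=-s_2$. As $s_1Y=P_0+s_2U$, we deduce
\[
s_1^2\la GY,Y\ra=\la GP_0,P_0\ra-s_2^2.
\]
Now \eqref{eq:horo} shows that $Bv=v_1U$ on all of $\ker s_1$. Thus $\rank B\le2$, a contradiction.
\end{proof}

\section{Hypersurfaces with a horizontal principal curvature}\label{sec:horizontal}

We now prove the central result of the article, and afterwards examine the only case it leaves out, namely $\lambda=0$ in $\C P^n$.

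\subsection{Homogeneity}\hfill

\begin{theorem}\label{th:main}
Assume that $M$ has a horizontal principal curvature $\lambda$, with $\lambda\ne0$ if $\e=1$. Then $M$ is standard.
\end{theorem}

\begin{proof}
Suppose that $M$ is not standard. If $\e=-1$, then by Proposition~\ref{prop:special} no horizontal principal curvature belongs to $\{0,1,-1\}$. So $\lambda\kappa\ne0$ in both ambient spaces, and Proposition~\ref{prop:reflection} gives $\Phi_o=\Phi^0+\rho(o)\Phi^1$ for every $o\in\Omega$. It follows that $\rho$ is a continuous function on $\Omega$. By Lemma~\ref{lemma:constant}, it is not constant on any open subset. We derive a contradiction in four steps.

\smallskip
\emph{Step 1: the poles.} Both $\Phi^0$ and $\Phi^1$ are linear combinations of two functions of the form $\Phi_o$. Hence their poles in the $x$-plane are simple, and are principal curvatures of $M$. Since $\Delta(\pm1)=4\kappa\ne0$, by \eqref{eq:Phi01} each root of $\Delta$ gives a pole of $\Phi^0$ of the same order. If $\Delta$ were constant, $\Phi^0$ would have a double pole at $x=\lambda$. Therefore $\Delta$ has two distinct real roots $\pm y_0$, which means that
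\[
\e=-1\qquad\text{and}\qquad 1/3<\lambda^2<3.
\]
This already proves the theorem for $\C P^n$.

Let $\mu_\pm$ be the principal curvatures with $y(\mu_\pm)=\pm y_0$. Taking residues at a principal curvature $\mu$ we get
\[
b_\mu=\alpha_\mu+\beta_\mu\rho,
\]
where $\alpha_\mu$ and $\beta_\mu$ are constants, and $\alpha_\mu\ne0$ if and only if $\mu=\mu_\pm$. The function $q(-y)/q(y)$ has opposite orders at $y_0$ and $-y_0$. Neither order is negative, because the poles of $\Phi^1$ are simple. So both are zero, and $\beta_{\mu_\pm}\ne0$.

Moreover, $\Phi^0$ and $\Phi^1$ are finite at $y=\infty$, so $b_\lambda$ vanishes on $\Omega$, and hence on $M$. The same reasoning applies to any other horizontal principal curvature. Consequently,
\begin{equation}\label{eq:simple}
b_\mu\not\equiv0\quad\text{implies}\quad m_\mu=1.
\end{equation}

\smallskip
\emph{Step 2: the function $\rho$ along a conic.} Fix $o\in\Omega$ with $\rho(o)\ne\pm1$, and a conic through $o$ as in \S\ref{subsec:conics}. Letting $y\to\infty$ in \eqref{eq:Phi01} we find
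\[
\Phi_z(\lambda)=c_1\bigl(1+(-1)^{d+1+\deg q}\rho(z)\bigr)
\]
for a constant $c_1\ne0$. In particular $\Phi_o(\lambda)\ne0$. By \eqref{eq:schur}, $\lambda$ has algebraic multiplicity $m_\lambda$ as an eigenvalue of $\tilde S_o$. Since $b_\lambda=0$, its eigenspace contains $T_\lambda$. Therefore $d=2n-m_\lambda=\deg q+1$, and
\begin{equation}\label{eq:atlambda}
\Phi_z(\lambda)=c_1(1+\rho(z)).
\end{equation}
Comparing the coefficients of $y^d$ in \eqref{eq:det}, we see that $a(z)\Phi_z(\lambda)=c_1(a(z)+a(z^*))$ is constant along the conic. This constant is not zero. Thus $a(z)$ is a non-zero multiple of $1+\ell(\tau)$, where $\ell$ is an odd Laurent polynomial, real for real $t$. Then
\begin{equation}\label{eq:bl}
\rho=\frac{1-\ell}{1+\ell},\qquad b_\mu=\frac{\alpha_\mu+\beta_\mu+(\alpha_\mu-\beta_\mu)\ell}{1+\ell},
\end{equation}
and $\ell\not\equiv0$ because $\rho(o)\ne1$.

\smallskip
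\emph{Step 3: the critical values of $\ell$.} Call $c\in\C$ a \emph{double value} if all zeros of $\ell-c$ in $\C\setminus\{0\}$ have even order. We claim that, if $\beta_\mu\ne0$ and $\alpha_\mu\ne\beta_\mu$, then
\[
c_\mu=\frac{\beta_\mu+\alpha_\mu}{\beta_\mu-\alpha_\mu}
\]
is a double value. Indeed, $c_\mu\ne-1$, so $a(z)\ne0$ at each zero of $\ell-c_\mu$. Near such a zero, $S_z$ is holomorphic in $\tau$, self-adjoint and diagonalizable, and $\mu$ is a simple eigenvalue by \eqref{eq:simple}. Hence $\mu$ has a holomorphic eigenvector $e$ with $\la e,e\ra\ne0$, and $b_\mu=\la U,e\ra^2/\la e,e\ra$ vanishes to even order. The claim follows from \eqref{eq:bl}.

By Theorem~\ref{th:known}(ii) we have $h\ge3$, so $b_\mu\not\equiv0$ for some $\mu\ne\mu_\pm$. For this $\mu$ we have $\alpha_\mu=0\ne\beta_\mu$. Thus $1$ is a double value, and so is $-1$, because $\ell$ is odd.

In particular, the number $r$ of zeros of $\ell-1$ in $\C\setminus\{0\}$, counted with multiplicities, is even. If $\ell$ were a polynomial in $\tau$ or in $\tau^{-1}$, then $r$ would be its degree, which is odd. So $\ell$ has poles at both $0$ and $\infty$. It follows that $d\ell/d\tau$ and each function $\ell-c$ have exactly $r$ zeros in $\C\setminus\{0\}$. A zero of $\ell\mp1$ of even order $j$ is a zero of $d\ell/d\tau$ of order $j-1\ge j/2$. Therefore the zeros of $\ell-1$ and $\ell+1$ account for all the zeros of $d\ell/d\tau$. We conclude that $\pm1$ are the only critical values of $\ell$, and hence its only double values.

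For $\mu=\mu_\pm$ both $\alpha_\mu$ and $\beta_\mu$ are non-zero. If they were different, $c_\mu$ would be a double value other than $\pm1$. So they coincide, and
\begin{equation}\label{eq:bpm}
b_{\mu_\pm}=\frac{2\alpha_{\mu_\pm}}{1+\ell}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Assume first that $\kappa>0$, so that real values of $t$ correspond to the circle $|\tau|=1$. There $b_{\mu_\pm}$ is bounded, so $\ell\ne-1$ by \eqref{eq:bpm}, and also $\ell\neq1$ since $\ell$ is odd. But the maximum of the real function $\ell$ on this circle is a critical value. This contradicts Step~3.

Assume now that $\kappa<0$, and let $t\to+\infty$. Then $|\ell|\to\infty$. By \eqref{eq:bpm} and \eqref{eq:atlambda}, both $b_{\mu_\pm}$ and $\Phi_z(\lambda)=\lambda-\la GU,U\ra$ tend to zero. Hence the limit operators of Proposition~\ref{prop:limit} satisfy $\la GU,U\ra=\lambda$, and $B$ has unit eigenvectors $e_\pm$, orthogonal to $U$, with eigenvalues
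\[
\delta_\pm=\mu_\pm-\lambda=\frac{\kappa}{\lambda(\pm y_0-1)}.
\]
On $\spann\{e_+,e_-\}$ we have $v_1=w_1=0$, and \eqref{eq:limit} reduces to
\begin{equation}\label{eq:plane}
\kappa\la v,w\ra+\lambda\|w\|^2+2\lambda^3w_2^2+6\kappa v_2w_2=0.
\end{equation}
We polarize this equation at $(e_+,e_-)$ and use $\kappa(\delta_++\delta_-)=-2\lambda\delta_+\delta_-$ to obtain
\[
2\lambda(\lambda^2-3)\,\delta_+\delta_-\,\la e_+,Y\ra\la e_-,Y\ra=0.
\]
So one of the vectors $e_\pm$ is orthogonal to $Y$. For that vector, \eqref{eq:plane} gives $0=\delta_\pm(\kappa+\lambda\delta_\pm)=\pm\lambda\delta_\pm^2y_0$. This is impossible, and the proof is complete.
\end{proof}

\subsection{The principal curvature zero in $\C P^n$}\hfill

Here opposite points of the conic have the same image in $\C P^n$, and comparing them gives less information. We complement it with a topological argument in the spirit of Ferus' work on totally geodesic foliations \cite{Fe}.

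\begin{proposition}\label{prop:zero}
Assume that $0$ is a horizontal principal curvature of $M\subset\C P^n$. Then $M$ is minimal, $m_0\ge3$ is odd, and $b_0\not\equiv0$. If all non-zero principal curvatures are simple, then $g+1$ is divisible by $8$ and by $2^{(m_0+1)/2}$.
\end{proposition}

\begin{proof}
We use \S\ref{subsec:conics} with $\lambda=0$. Now $\Q$ is the unit sphere of the Euclidean space $N=V^\perp\cap f^\perp$, whose dimension $k$ is at least $2$. As $L$ is open in $\Q$, rational identities extend from $L$ to $\Q$. In particular, by \eqref{eq:lift}, $\tr\tilde S_z^2=\tr S^2+2$ is constant where $a(z)\ne0$. By \eqref{eq:sigma}, $\tilde S_z|_V$ is the inverse of the operator associated with $\sigma_z$. Hence $|a|$ is bounded away from zero, and $\tilde S_z$ is defined on all of $\Q$. We have
\[
\ker\tilde S_z=N\cap z^\perp,\qquad H_{-z}=H_z,\qquad S_{-z}=-S_z,\qquad U_z=-Jf.
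\]
Thus the spectrum of $S$ is symmetric about $0$. So $M$ is minimal and $m_0$ is odd.

By \eqref{eq:lift}, $\ker\tilde S_z$ consists of the vectors $v+sJz$, $v\in H_z$, with $S_zv=-sU$ and $\la v,U\ra=0$. Put $\psi(z)=\sum_{\mu\ne0}b_\mu(z)/\mu$. The dimension of the kernel is then
\[
k-1=\begin{cases}
m_0-1&\text{if } b_0(z)\ne0,\\
m_0&\text{if } b_0(z)=0,\ \psi(z)\ne0,\\
m_0+1&\text{if } b_0(z)=0,\ \psi(z)=0.
\end{cases}
\]
Hence the same alternative holds at all points of $\Q$. The second one is impossible, since $\psi$ is odd and continuous. In the third one, $k$ is odd and the kernel always contains a vector with $s\ne0$. Then $Jz$ is never orthogonal to $N$, so the skew form $\la J\cdot,\cdot\ra$ is non-degenerate on the odd-dimensional space $N$, which is absurd. Therefore $b_0>0$ on $\Q$, and $m_0=k\ge3$.

Now let all non-zero principal curvatures be simple, and let $U_0(z)$ be the projection of $U$ onto $T_0(z)$. Then
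\[
V=\Image\tilde S_z=\R Jz\oplus\R U_0(z)\oplus\bigoplus_{\mu\ne0}T_\mu(z).
\]
Since $\Q$ is simply connected, each line bundle $T_\mu$ with $\mu>0$ has a unit section $e_\mu$, and $e_\mu(-z)$ spans $T_{-\mu}(z)$. Put $j=(g+1)/2$. The $j$ odd maps $Jz$, $e_\mu(z)-e_\mu(-z)$ and the $j$ even maps $U_0(z)$, $e_\mu(z)+e_\mu(-z)$ form a basis of $V$ at each $z\in\Q$. Consequently, the sum of $j$ copies of the tautological line bundle of $\R P^{k-1}$ is stably trivial. By Adams \cite[Theorem~7.4]{Ad}, this happens only if $2^u$ divides $j$, where $u$ is the number of integers in $[1,k-1]$ congruent to $0$, $1$, $2$ or $4$ modulo $8$. As $k\geq3$ is odd, $u\ge\max\{2,(k-1)/2\}$, and the result follows.
\end{proof}

\section{Proofs of Theorems A, B and C}\label{sec:proofs}

\begin{proof}[Proof of Theorem A]
Homogeneous hypersurfaces of $\C H^n$ satisfy $g\le5$, and $g\le4$ if $n=3$ \cite{BD09}. So (i) implies (ii). Since $h\le g$, (ii) implies (iii). If (iii) holds, then $M$ has a horizontal principal curvature, and Theorem~\ref{th:main} gives (i).
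\end{proof}

\begin{proof}[Proof of Theorem B]
For $n\ge3$, every hypersurface in Takagi's list has a multiple non-zero principal curvature; see the tables in \cite{Ta75,NR}. The converse is contained in Theorem~\ref{th:main}.

Assume that $M$ is not standard. By Theorem~\ref{th:main}, each non-zero principal curvature $\mu$ is simple and has $b_\mu\not\equiv0$. If $0$ is not a horizontal principal curvature, then $h=g=2n-1$. Otherwise, Proposition~\ref{prop:zero} shows that $M$ is minimal, $h=g$, and $g\equiv7\pmod8$. Moreover, $m_0=2n-g$ and $2^{(m_0+1)/2}\le g+1<2n$, whence $g>2n-1-2\log_2n$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Assume that $M$ is not standard. Then $g\ge4$ by Theorem~\ref{th:known}(i), so $n\ge3$. By Theorems~A and~B, $h=g$ is odd and greater than $2n-1-2\log_2n$. In particular $h\ge5$, and $h=5$ is only possible if $2n-1=5$. Hence none of the conditions (i)--(iii) holds.
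\end{proof}

\end{document}
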